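\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\ind}{{\rm ind}_{\rm nor}}

\begin{document}

\title{Lipschitz-Killing curvatures and comparison geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed sets, definable in an o-minimal structure, whose inner metric has curvature bounded below in the sense of Alexandrov, and those which satisfy the condition $\RCD(K,N)$. They are the normal pseudomanifolds on which a sectional, respectively Ricci, version of the second Lipschitz-Killing curvature is bounded below. No metric hypothesis is made on the singularities. As a corollary, the theorems of Myers, Bishop and Cheeger-Gromoll hold for definable sets.
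\end{abstract}

\maketitle

\section{Introduction}
Let $M\subset\R^n$ be a closed connected smooth submanifold of dimension $m$, with $2\le m<n$. By the Gauss equation, the sectional curvature of a plane $E\subset T_xM$ is
$$\frac1{b_{n-m}}\int_{S_{T_xM^\perp}}\det(II_{x,v}|_E)\,dv,$$
where $II_{x,v}$ is the second fundamental form in the unit normal direction $v$. The sum of these numbers over the coordinate planes is a multiple of the second Lipschitz-Killing curvature. These local integrals govern the global inner geometry of $M$. By Toponogov's theorem, they are at least $\kappa$ exactly when $M$ is an Alexandrov space of curvature $\ge\kappa$. Similarly, the Ricci curvature is at least $K$ exactly when $M$ satisfies the curvature-dimension condition $\RCD(K,m)$.

Both sides of these equivalences make sense for a singular set $X$ that is semi-algebraic, compact subanalytic or, more generally, definable in an o-minimal structure. Such a set has an inner metric $d$. It also carries the Lipschitz-Killing measures $\Lambda_k(X,-)$ of Fu \cite{Fu} and Br\"ocker and Kuppe \cite{BK}, which Dutertre \cite{Du} expressed through the volumes of polar images. The link between the two is understood for surfaces (see \cite{BKS,B3}). In higher dimension, Bernig \cite{B1} proved that if $(X,d)$ is an Alexandrov space of dimension $m$, then the scalar curvature measure $\Lambda_{m-2}(X,-)$ has the expected lower bound. He also refined this measure into a measure-valued curvature tensor \cite{B2,B3}. To our knowledge, the converse question has remained open in all dimensions $m\ge3$: does a bound on this curvature imply a comparison theorem on $X$?

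Our first purpose is to answer it. Let $X\subset\R^n$ be closed, connected and definable, of dimension $m\ge2$. Inserting the normal Morse index in the integral above gives a sectional curvature on the strata of dimensions $m$, $m-1$ and $m-2$ (Definition \ref{DefSec}). On a normal pseudomanifold (Definition \ref{DefNormal}), for instance on a topological manifold, the inequality $\sec_X\ge\kappa$ means the following:
\begin{enumerate}
\item the sectional curvature of the smooth part is at least $\kappa$,
\item along a stratum of codimension one, the second fundamental forms of the adjacent sheets have a non-negative sum,
\item the total angle around a stratum of codimension two is at most $2\pi$, or at most $\pi$ on the boundary.
\end{enumerate}
In Theorem \ref{MainSec} we prove that
$$(X,d)\hbox{ has Alexandrov curvature}\ge\kappa\iff
\left\{\begin{array}{l}X\hbox{ is a normal pseudomanifold,}\\ \sec_X\ge\kappa.\end{array}\right.$$
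Our second purpose is the same result for the Ricci curvature. We write $\Ric_X\ge K$ when (1) is replaced with the bound $\Ric\ge K$. With $\mu$ the volume measure, we prove in Theorem \ref{MainRic} that
$$(X,d,\mu)\hbox{ is an }\RCD(K,m)\hbox{ space}\iff
\left\{\begin{array}{l}X\hbox{ is a normal pseudomanifold,}\\ \Ric_X\ge K.\end{array}\right.$$
Thus no curvature condition is needed in codimension three or more, however degenerate $X$ may be there. Some global and local consequences are drawn in Corollaries \ref{CorGlobal} and \ref{CorLimit}.

The closest earlier result is due to Bertrand, Ketterer, Mondello and Richard \cite{BKMR}. They obtained these equivalences for compact spaces with no stratum of codimension one and with an iterated edge metric, that is, a metric which approaches a conical model at a power rate along every stratum. Singular sets of codimension at least four were treated by Honda and Sun \cite{HS}, assuming doubling and a Poincar\'e inequality. Antonelli and Sz\'ekelyhidi \cite{AS} reached codimension greater than $3-\frac1{m-1}$ for $L^\infty$ metrics on manifolds. The preprint \cite{OA} characterizes Alexandrov spaces among spaces already known to be RCD. Definable sets fall outside these settings. They may have horns and wrinkles at many scales, their curvature may be unbounded along a hypersurface, and they may approach their tangent cones more slowly than any power.

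The main difficulty lies in codimension two, which is critical. There we transfer the Ricci bound to the two-dimensional normal slices (Lemma \ref{Slice}) and deduce a dichotomy (Proposition \ref{Length}). Either $X$ is Dini-close to a warped product of angle at most $2\pi$, or it is so thin that the stratum behaves as if it had codimension three. Several other ideas are borrowed. The smoothing in codimension one is in the spirit of \cite{Ko,Sch}. The use of a power less than one of the gradient in codimension three comes from the refined Kato inequality, as in \cite{AS}. The passage from RCD to Alexandrov spaces is an argument of Kapovitch given in \cite{BKMR}, and it rests on a theorem of Li \cite{Li}.

We fix some notation and conventions:
\begin{itemize}
\item ``definable'' refers to an arbitrary o-minimal structure on the real field \cite{DM},
\item $X\subset\R^n$ is closed, connected and definable, of dimension $m\ge2$, $d$ is its inner metric and $\mu$ is the $m$-dimensional Hausdorff measure on $X$,
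\item $b_k$ and $s_k$ are the volumes of the $k$-dimensional unit ball and unit sphere, so that $s_{k+1}=2\pi b_k$, and $S_P$ is the unit sphere of a linear space $P$,
\item $T_r(Z)$ is the set of points of $X$ at Euclidean distance less than $r$ from $Z$,
\item ``smooth'' means of class $C^k$ with $k$ finite and as large as needed,
\item ``generic'' means outside a definable subset of smaller dimension,
\item $c$ and $C$ are positive constants that may change from line to line.
\end{itemize}

Section 2 gathers the background and defines the sectional curvature. Section 3 describes $X$ near its strata of codimension one and two. The theorems are proved in Section 4.

\section{Definable sets, curvature bounds and Lipschitz-Killing curvatures}

\subsection{Definable sets}
In a definable family of sets of dimension at most $j$, the $j$-volume inside a ball of radius $r$ is at most $Cr^j$ (see \cite{YC}). Applied to the graphs of the tangent maps, this bounds the total curvature in a definable family of curves. Moreover a bounded definable set $Z$ of dimension at most $j$ is covered by $Cr^{-j}$ balls of radius $r\le1$, so
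\begin{equation}\label{Tube}
\mu(T_r(Z))\le Cr^{m-j}.
\end{equation}

\begin{lemma}\label{Generic}
Let $f(z,r)$ be a definable function, defined for $z$ in a smooth definable manifold and $0<r<\epsilon(z)$, and bounded as $r\to0$ for each $z$. A generic point has a neighborhood $U$ such that $f$ is smooth on some $U\times\,]0,r_0[$, and $f$ and its $z$-derivatives extend continuously to $r=0$.
\end{lemma}
\proof By cell decomposition, near a generic point $f$ is smooth, is monotone in $r$ and has a continuous limit. The convergence is locally uniform by Dini's theorem. Suppose that $|\partial_{z_i}f|\to\infty$ for $z$ in an open set. The same argument applied to $1/\partial_{z_i}f$ makes this uniform on a smaller open set, which contradicts the mean value theorem. So $\partial_{z_i}f$ generically satisfies the hypothesis, and we iterate. \endproof

We will use the following theorem of Kurdyka and Parusi\'nski \cite{KP} (see \cite{KO} for the subanalytic case). For each $\epsilon>0$, a definable set is a finite union of definable sets $A_i$ such that any $x,y\in A_i$ are joined in $A_i$ by a path of length at most $(1+\epsilon)|x-y|$. Hence $(X,d)$ is a proper geodesic space with the usual topology, $\mu$ is also the Hausdorff measure of $d$, and $d(x,y)/|x-y|\to1$ as $y\to x$.

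\begin{definition}\label{DefNormal}
{\rm We call $X$ a normal pseudomanifold if it has pure dimension $m$, if it is a topological manifold with boundary outside a definable set of dimension at most $m-2$, and if no closed definable set of dimension at most $m-2$ disconnects a connected open subset of $X$.}
\end{definition}

\begin{lemma}\label{Paths}
Let $X$ be a normal pseudomanifold and let $Z\subset X$ be closed and definable, of dimension at most $m-2$. The inner metric $d^\circ$ of $X\setminus Z$ is the restriction of $d$.
\end{lemma}
\proof Decompose $X\setminus Z$ into sets $A_1,\ldots,A_l$ as above. Their closures cover $X$. Since $d^\circ$ and $d$ agree locally, $d^\circ$ is continuous, and $d^\circ(x,y)\le(1+\epsilon)|x-y|$ on $\overline{A_i}\setminus Z$. Taking last exit points, we find along any path of $X$ a chain of at most $l+1$ points, from its origin to its end, in which consecutive points lie in a common $\overline{A_i}$.

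Let $x\in X$ and let $U$ be the component of $\{y\in X:|y-x|<r\}$ containing $x$. The set $U\setminus Z$ is path connected, so by the chain property its $d^\circ$-diameter is at most $2l(1+\epsilon)r$. Hence $d^\circ$ extends continuously to $X\times X$, and the above inequality holds on all of $\overline{A_i}$. The chain property for a shortest path of $X$ now gives $d^\circ\le(1+\epsilon)d$. \endproof

\subsection{Lower curvature bounds}
A complete length space is an Alexandrov space of curvature $\ge\kappa$ if, for any four points $p,x_1,x_2,x_3$, the three comparison angles at $p$ in the plane of curvature $\kappa$ have sum at most $2\pi$ \cite{BGP}. In an $\RCD(K,N)$ space, we always take $N$ finite and the measure of full support. We need four known results.

(R1) A proper length space with a measure of full support and polynomial growth is $\RCD(K,N)$ if and only if the following holds \cite{AGS,EKS,AMS,CM}. The Sobolev space $H^1$ is a Hilbert space, every $u\in H^1$ with $|\nabla u|\le1$ has a $1$-Lipschitz representative, and
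\begin{equation}\label{Bochner}
\frac12\Delta|\nabla u|^2\ge\frac{(\Delta u)^2}N+\langle\nabla u,\nabla\Delta u\rangle+K|\nabla u|^2
\end{equation}
whenever $u,\Delta u\in H^1$. Here \eqref{Bochner} is tested against the functions $\chi\ge0$ in the domain of $\Delta$ such that $\chi$ and $\Delta\chi$ are bounded. If $|\nabla u|^2\in H^1$, it is equivalent to test it against all bounded $\chi\ge0$ in $H^1$, as one sees by approximating $\chi$ with $j(j-\Delta)^{-1}\chi$.

(R2) In an $\RCD(K,N)$ space, geodesics do not branch \cite{De} and tangent cones are $\RCD(0,N)$ \cite{GMS}. For a point $p$ and a bounded Borel set $B$, almost every $q\in B$ is the end of a unique geodesic $\gamma_q$ defined on $[0,1]$ and starting at $p$. The image of $\mu|_B$ under $q\mapsto\gamma_q(t)$ is at most $Ct^{-N}\mu$ \cite{St}.

(R3) An $m$-dimensional Alexandrov space of curvature $\ge\kappa$, with its Hausdorff measure, is $\RCD((m-1)\kappa,m)$ \cite{Pe,ZZ,KMS}.

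(R4) Let $Y$ be an $m$-dimensional length space, not necessarily complete, with curvature $\ge\kappa$ locally. If every point of $Y$ is joined to almost every point by a shortest path in $Y$, then the completion of $Y$ is an Alexandrov space of curvature $\ge\kappa$ \cite{Li}.

\subsection{Sectional curvature of a definable set}
We equip $X$ with a finite smooth definable Whitney stratification. For $x$ in a stratum $S$ and a unit vector $v\perp T_xS$, the normal Morse index is
$$\ind(v,x)=1-\chi\big(\{y\in X\cap(x+T_xS^\perp):|y-x|\le\epsilon,\ \langle v,y-x\rangle=-\epsilon'\}\big),$$
where $0<\epsilon'\ll\epsilon\ll1$. We write $II_{x,v}=\langle II_x,v\rangle$, where $II_x$ is the vector-valued second fundamental form of $S$.

\begin{definition}\label{DefSec}
{\rm For a linear subspace $Q\subset T_xS$ of dimension $m-2$, we set
$$\sec(x,Q)=\frac1{b_{n-m}}\int_{S_{T_xS^\perp}}\ind(v,x)\det\big(II_{x,v}|_{T_xS\cap Q^\perp}\big)\,dv .$$
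An empty determinant equals $1$, and $\sec(x,Q)=0$ if $\dim S=n$.

Suppose that $\sec(x,\cdot)\ge0$ for almost every $x$ in each stratum of dimension $m-1$ or $m-2$. We then write $\sec_X\ge\kappa$, respectively $\Ric_X\ge K$, if the $m$-dimensional strata have sectional curvature $\ge\kappa$, respectively Ricci curvature $\ge K$.}
\end{definition}

The sum of the $\sec(x,Q)$ over the coordinate subspaces of an orthonormal basis of $T_xS$ is $2\pi$ times the density of $\Lambda_{m-2}(X,-)$ on $S$ (see \cite{BK} or \cite[\S2.3]{Du}). This is a pointwise form of the refinement of $\Lambda_{m-2}$ introduced by Bernig \cite{B2}.

The two inequalities are unchanged when we refine the stratification. Indeed, suppose that a new stratum lies in an old one of larger dimension. Almost every vector normal to the new stratum is not normal to the old one, so its index is zero.

A stratum $W$ of dimension $m-1$ will be called a \emph{wall}. Near a generic point of $W$, $X$ is the union of $W$ and finitely many \emph{sheets}. Each sheet has a definable parametrization $z+r\xi(z,r)$, where $z\in W$ and $\xi$ is a unit vector normal to $W$ at $z$. By monotonicity $r\partial_r\xi\to0$. Lemma \ref{Generic}, applied to $\xi$ and $r\partial_r\xi$, shows that the closed sheet is a $C^1$ manifold with boundary. Its inner conormal is $w=\xi(z,0)$.

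For $z$ in a stratum $S$ of dimension $m-2$, we consider the \emph{link}
$${\rm Lk}(z,r)=\{x\in X\cap(z+T_zS^\perp):|x-z|=r\},$$
its length $\ell(z,r)$ and the \emph{total angle} $\theta(z)=\lim_{r\to0}\ell(z,r)/r$.

\begin{lemma}\label{Formulas}
On a stratum of dimension $m$, $\sec(x,Q)$ is the sectional curvature of the plane $T_xS\cap Q^\perp$. At a generic point of a wall, with conormals $w_i$, we have
$$\sec(x,Q)=A_x(e,e),\qquad A_x=\sum_i\langle II_x,w_i\rangle,$$
where $e\perp Q$ is a unit tangent vector of the wall. On a stratum $S$ of dimension $m-2$, we have, for small $r$,
$$\sec(z,T_zS)=2\pi-\pi\chi({\rm Lk}(z,r))-\theta(z).$$
\end{lemma}
\proof The first assertion is the Gauss equation. On a wall, $\ind(v,x)=1-\#\{i:\langle v,w_i\rangle<0\}$ for almost all $v$, and $\int_{\langle v,w_i\rangle<0}v\,dv=-b_{n-m}w_i$.

In the last case, for generic $v$ and small $r$, $1-\ind(v,z)$ is the Euler characteristic of the part of the link where $\langle v,x-z\rangle\le0$. Therefore
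$$\ind(v,z)+\ind(-v,z)=2-\chi({\rm Lk}(z,r))-\#\big({\rm Lk}(z,r)\cap(z+v^\perp)\big).$$
The mean value of the last cardinality is $\ell(z,r)/\pi r$ by the Cauchy-Crofton formula. Dominated convergence shows that $\theta(z)$ exists and gives the result. \endproof

\section{Strata of codimension one and two}
In this section $X$ has pure dimension $m$. We first add walls, using a triangulation, so that every stratum of dimension $m-2$ lies in the closure of a wall. We then refine the stratification by descending dimension, so that all the points of the strata of dimension $m-1$ and $m-2$ are generic for the finitely many properties used below. Let $\Sigma$, respectively $\Sigma'$, be the union of the strata of dimension at most $m-2$, respectively $m-3$. We put $X^\circ=X\setminus\Sigma$ and denote by $g$ the induced Riemannian metric.

\subsection{Walls}
\begin{lemma}\label{Fermi}
Let $x$ be local coordinates on a wall. Each adjacent closed sheet has $C^1$ coordinates $(x,s)$, $s\ge0$, smooth for $s>0$, in which $g=ds^2+h_s$. The tensors $h$ and $h'=\partial_sh$ and their $x$-derivatives are continuous up to $s=0$, and $h'_0=-2\langle II,w\rangle$.
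\end{lemma}
\proof Call a function admissible if it is smooth off the wall and is continuous up to the wall together with its tangential derivatives. The parametrization $z+r\xi$ and its $r$-derivative are admissible. Hence so is $g$, which is a product metric at $r=0$.

Near $p=0$, the equation $|p\,dz+q\,dr|_g=1$ has a solution $q=H(z,r,p)>0$ whose derivatives in $(z,p)$ are continuous up to $r=0$. The geodesics parametrized by $r$ satisfy $dz/dr=-\partial_pH$ and $dp/dr=\partial_zH$. The solution starting from $(x,0)$ at $r=0$ and its arc length $s$ depend smoothly on $x$, and so do their $r$-derivatives. Thus $(x,s)$ are $C^1$ coordinates, in which the parametrization $G$ of the sheet and $\partial_sG$ are admissible.

The product $\langle\partial_sG,\partial_xG\rangle$ is constant along each geodesic and vanishes at $s=0$. So $g=ds^2+h$ with $h=\langle\partial_xG,\partial_xG\rangle$, and $h'_0=2\langle\partial_xw,\partial_xG\rangle=-2\langle II,w\rangle$. \endproof

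For the rest of this section, $X$ is a normal pseudomanifold, so a wall has one or two sheets. If it has two, we take $s\le0$ on the second. If it has one, we double the sheet by setting $h_{-s}=h_s$. In both cases we obtain a Lipschitz metric $g$ on a ball of $\R^m$.

\begin{lemma}\label{Smoothing}
If $\Ric_X\ge K$, respectively $\sec_X\ge\kappa$, then on a smaller ball $g$ is the uniform limit of smooth metrics $g_\epsilon$ with Ricci curvature $\ge K-o(1)$, respectively with sectional curvature $\ge\kappa-o(1)$.
\end{lemma}
\proof The jump of $h'$ at $s=0$ is $-2A$, where $A\ge0$ is the form of Lemma \ref{Formulas}, or twice this form for a doubled sheet. For $s\ne0$ and vectors $a,b$ tangent to the levels of $s$, the curvature tensor satisfies
\begin{align*}
\Rm(a,\partial_s,\partial_s,a)&=-\tfrac12h''(a,a)+\tfrac14|h'a|^2,\\
\Rm(a,b,b,a)&=\Rm_h(a,b,b,a)-\tfrac14\big(h'(a,a)h'(b,b)-h'(a,b)^2\big).
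\end{align*}
Its mixed components are linear in $h'$ and $\partial_xh'$, with continuous coefficients. Either hypothesis therefore gives $h''\le Ch$ for $s\neq 0$. Since $h'$ is uniformly continuous on each side, it follows that
\begin{equation}\label{Small}
\int_{s-\epsilon}^{s+\epsilon}|\Rm|\to0\quad\hbox{as }\epsilon\to0,\hbox{ uniformly in }(x,s).
\end{equation}

Let $\omega$ be a smooth even probability density, supported in $[-1,1]$ and non-increasing on $[0,1]$. Put $\omega_\epsilon(s)=\omega(s/\epsilon)/\epsilon$ and $g_\epsilon=ds^2+h*\omega_\epsilon$, the convolution being taken in $s$. The function $t(s)=\int_{-\infty}^s\omega_\epsilon$ satisfies $t(1-t)\le\epsilon\omega_\epsilon$. We have $(h*\omega_\epsilon)''=h''*\omega_\epsilon-2\omega_\epsilon A$. For a quadratic form $\Phi$ with continuous coefficients, we also have
$$\Phi(h'*\omega_\epsilon)=\Phi(h')*\omega_\epsilon-t(1-t)\Phi(2A)+o(1),$$
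because near $s=0$ the convolution averages the two limits of $h'$ with weights $t$ and $1-t$. Hence, in coordinates,
$$\Rm_{g_\epsilon}=\Rm*\omega_\epsilon+P_\epsilon+o(1),$$
where $P_\epsilon$ has no mixed components and
\begin{align*}
P_\epsilon(a,\partial_s,\partial_s,a)&=\omega_\epsilon A(a,a)-t(1-t)|Aa|^2,\\
P_\epsilon(a,b,b,a)&=t(1-t)\big(A(a,a)A(b,b)-A(a,b)^2\big).
\end{align*}
As $A\ge0$, we have $|Aa|^2\le CA(a,a)$. So for small $\epsilon$, $P_\epsilon$ is a non-negative form on bivectors. Evaluating on constant vectors proves the sectional statement. For the Ricci curvature we contract with $g_\epsilon^{-1}$. Since $g$ is Lipschitz, the contraction of $\Rm*\omega_\epsilon$ differs from $\Ric*\omega_\epsilon$ by at most $C\epsilon\,|\Rm|*\omega_\epsilon$, which tends to $0$ by \eqref{Small}. \endproof

\subsection{Polar coordinates in codimension two}
Let $S$ be a stratum of dimension $m-2$ and let $U$ be a small coordinate ball of $S$ centered at $z_0$. Let $\pi_S$ be the nearest point projection onto $S$. We write the points near $z_0$ as
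$$x=z+r\xi,\qquad z=\pi_S(x),\quad r=|x-z|,$$
and set $X_U=\{x\in X: z\in U,\ 0<r<r_0\}\subset X^\circ$. We shrink $U$ and $r_0$ when needed. Let $\gamma(x)$ be the tangent space at $x$ of the stratum through $x$, seen as a point of a Grassmannian.

\begin{lemma}\label{Lifts}
There is an increasing function $\delta(r)\ge r$ with $\int_0\delta(r)\,dr/r<\infty$ such that, for every $x\in X_U$, the space $\gamma(x)$ contains vectors $Z_1,\ldots,Z_{m-2}$ and $V$ with
\begin{align*}
d\pi_S(Z_i)&=\partial_{z_i},& dr(Z_i)&=0,& |d\xi(Z_i)|+|d\gamma(Z_i)|&\le C,\\
d\pi_S(V)&=0,& dr(V)&=1,& r|d\xi(V)|&\le\delta(r).
\end{align*}
In particular $Z_i=\partial_{z_i}+O(r)$ and $|V-\xi|\le\delta(r)$.
\end{lemma}
\proof Let $c_i(x)\in[0,\infty]$ be the infimum of $|d\xi(Z)|+|d\gamma(Z)|$ over the $Z\in\gamma(x)$ with $d\pi_S(Z)=\partial_{z_i}$ and $dr(Z)=0$. Suppose that its supremum over ${\rm Lk}(z,r)$ tends to infinity as $r\to0$, for $z$ in an open set. Definable choice gives points $x(z,r)\in{\rm Lk}(z,r)$ with $c_i(x(z,r))\to\infty$. Near a generic $z$ they lie in a single stratum. By Lemma \ref{Generic}, the vector $Z=\partial_{z_i}x$ has bounded $d\xi(Z)$ and $d\gamma(Z)$, a contradiction. So the supremum is bounded for generic $z$, and locally uniformly so by Lemma \ref{Generic}. This gives the $Z_i$.

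Next let $c_0(x)$ be the infimum of $|d\xi(V)|$ over the $V\in\gamma(x)$ with $d\pi_S(V)=0$ and $dr(V)=1$. Let $b(r)$ be its supremum over the points of $X_U$ at distance $r$ from $S$. Choose a definable arc $x(r)=z(r)+r\xi(r)$ with $c_0(x(r))\ge\min(b(r)/2,1/r)$. The vector $V=x'-\sum z_i'Z_i$ shows that $c_0(x(r))\le|\xi'|+C|z'|$. This is integrable, since bounded definable arcs have finite length. By o-minimality $b$ is integrable near $0$ and $rb(r)$ tends monotonically to $0$. We take $\delta(r)=r+rb(r)$. \endproof

The proper map $(\pi_S,r):X_U\to U\times\,]0,r_0[$ is thus a submersion on the walls and on the sheets. It is a fibration whose fibers, the links, are compact one-dimensional manifolds with boundary. Each component of $X_U$ accumulates on $U$, so $X_U\cup U$ is connected. By normality $X_U$ is connected, and hence so are the links. We put $I=\R/2\pi\mathbb Z$ if they are circles and $I=[0,\pi]$ if they are arcs. By Lemma \ref{Formulas},
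\begin{equation}\label{Angle}
\sec(z,T_zS)=|I|-\theta(z).
\end{equation}

\begin{lemma}\label{Polar}
The function $\theta$ is Lipschitz on $U$. If $\theta(z_0)>0$, there is a locally bi-Lipschitz homeomorphism $(z,r,\varphi):X_U\to U\times\,]0,r_0[\,\times I$ with the following property. For $z_1\in U$, let
$$g_1=|dz|^2+dr^2+\Big(\frac{\ell(z_1,r)}{|I|}\Big)^2d\varphi^2,$$
where $|dz|^2$ is the metric of $S$ frozen at $z_1$. Then $\ell(z_1,r)\ge cr$, and almost everywhere
$$|g-g_1|\le C\big(\delta(r)+|z-z_1|\big)g_1 .$$
\end{lemma}
\proof The walls cut each rescaled link $\xi({\rm Lk}(z,r))$ into a fixed number of $C^1$ arcs, smooth in their interior and of bounded total curvature. Let $l(x)$ be the length along the rescaled link from a fixed wall to $\xi(x)$. If the links are arcs, we take this wall at one end.

By the first variation formula, the rate of change of the length of a moving arc is at most its total curvature times its maximal normal speed, plus the speeds of its ends. This remains true for $C^1$ ends: cut them off, integrate in time and pass to the limit. So Lemma \ref{Lifts} shows that $l$ and $\ell$ are locally Lipschitz, with
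$$|Z_il|+|\partial_{z_i}(\ell/r)|\le C,\qquad |Vl|+|\partial_r(\ell/r)|\le C\delta(r)/r.$$
Hence $\ell/r$ converges uniformly to $\theta$, which is Lipschitz. If $\theta(z_0)>0$, then $\ell\ge cr$ and $\ell(z,r)/\ell(z_1,r)=1+O(|z-z_1|)$.

Put $\varphi=|I|\,rl/\ell$ and let $e$ be the unit tangent vector of the link. In the coordinates $(z,r,\varphi)$ we have
$$Z_i=\partial_{z_i}+O(1)\partial_\varphi,\qquad V=\partial_r+O(\delta/r)\partial_\varphi,\qquad e=\frac{|I|}{\ell(z,r)}\partial_\varphi.$$
Since $|\partial_\varphi|_{g_1}\le Cr$, the Gram matrices of this frame for $g$ and $g_1$ differ by $O(\delta(r)+|z-z_1|)$. \endproof

\subsection{Curvature of the normal slices}
We now assume that $\Ric_X\ge K$. For $z\in U$, let $F=X_U\cap(z+T_zS^\perp)$. The walls meet this surface in curves, its \emph{edges}, which cut it into smooth \emph{sectors}. Its curvature measure $\Omega$ is the Gauss curvature $K_F\,dA$ of the sectors plus, on each edge, the sum of the geodesic curvatures from the adjacent sides.

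\begin{lemma}\label{Slice}
The negative part of $\Omega$ has mass at most $Ct$ on $F\cap\{r\le t\}$, uniformly in $z$.
\end{lemma}
\proof At a point $x$ of a sector, let $e_1,e_2$ be an orthonormal basis of $E=T_xF$. Let $\nu_1,\ldots,\nu_{m-2}$ be an orthonormal basis of its orthogonal complement in $T_xX$. Put
$$J_1=|d\gamma(e_1)|+|d\gamma(e_2)|,\qquad J_2=|d\gamma(e_1)\wedge d\gamma(e_2)|.$$
The surfaces $\{((x-z)/t,\gamma(x)):x\hbox{ in a sector},\ r\le t\}$ form a bounded definable family. Their areas are bounded, that is,
\begin{equation}\label{Area}
\int_{F\cap\{r\le t\}}(t^{-2}+t^{-1}J_1+J_2)\,dA\le C.
\end{equation}

The space $T_zS$ is orthogonal to $E$ and makes an angle $O(r)$ with $T_xX$. So $\nu_j$ is the projection on $T_xX$ of a vector $\zeta_j\in T_zS$ with $\zeta_j-\nu_j=O(r)$. Since $II^F\perp\zeta_j$, we get
$$\langle II^F,\nu_j\rangle=-\langle II^X|_E,\zeta_j-\nu_j\rangle.$$
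Recall that $d\gamma(a)=II^X(a,\cdot)$. The Gauss equation for $F\subset X$ then gives
$$|K_F-\Rm(e_1,e_2,e_2,e_1)|\le Cr^2J_2 .$$
Let $Z$ be the combination of the $Z_i$ with $d\pi_S(Z)=d\pi_S(\nu_j)$. The vector $\nu_j-Z$ lies in $E$. It has norm $O(r)$, because $\nu_j\perp E$ and $Z$ is within $O(r)$ of $T_zS$. As $d\gamma(Z)$ is bounded,
$$|\Rm(e_1,\nu_j,\nu_j,e_1)|\le C|d\gamma(e_1)\wedge d\gamma(\nu_j)|\le C(J_1+rJ_2).$$
So $\Ric(e_1,e_1)\ge K$ implies $K_F\ge-C(1+J_1+rJ_2)$, and \eqref{Area} gives the bound on the sectors.

Now let $\Gamma$ be an edge, parametrized by arc length. The orthogonal complement of $\Gamma'$ in the tangent space of its wall is within $O(r)$ of $T_zS$. Hence the inner conormals of $\Gamma$ in $F$ are $w_i+O(r)$. The density of $\Omega$ on $\Gamma$ is therefore
$$A(\Gamma',\Gamma')+O(r)|\Gamma''|\ge-Cr|\Gamma''|,$$
and $\int|\Gamma''|\le C$. \endproof

\begin{proposition}\label{Length}
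We have $\ell(z,r)\le(|I|+C\delta(r))\,r$ for $z\in U$. If $\theta(z_0)=0$, then $\ell(z,r)\le Cr^2$ for $(z,r)$ near $(z_0,0)$.
\end{proposition}
\proof We apply the same computation to two radial functions on $F$. Let $\rho\sim r$ be smooth, and suppose that its level curves form a definable family, up to a change of parameter. Let $L(t)$ be the length of $\{\rho=t\}$. Let $\beta(t)$ be the supremum on this curve of $\big||\nabla^P\rho|-1\big|$, where $\nabla^P$ is the gradient along the sector or the edge $P$ containing the point. Assume that $\beta(t)\to0$. Then for small $t'<t$, each sector meets $\{t'\le\rho\le t\}$ in a quadrilateral, and the level curves are connected.

Let $k$ be the geodesic curvature of the level arcs, counted positively for circles in a plane. At an end of a level arc, let $\alpha$ be the angle between the edge and $\nabla^F\rho$, counted positively if the sector widens. Put
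$$\tau(t)=\int_{\rho=t}k+\sum\alpha .$$
The Gauss-Bonnet formula on the quadrilaterals and the first variation formula give
$$\tau(t)-\tau(t')=-\Omega(\{t'<\rho<t\}),\qquad L'(t)=\int_{\rho=t}\frac k{|\nabla^F\rho|}+\sum\frac{\tan\alpha}{|\nabla^F\rho|}\quad\hbox{a.e.}$$
The sectors are only $C^1$ along the edges, so we justify these formulas by cutting along the hypersurfaces $\{s=\epsilon\}$ of Lemma \ref{Fermi}. Their traces on $F$ converge to the edges in $C^2$, while $k$ and $K_F$ are integrable.

We have $\int|k|\le C$. Also $\cos\alpha$ is the ratio of the norms of the gradients along the edge and along the sector, so $\alpha^2\le C\beta$. Hence $|L'-\tau|\le C\beta$. If $L(t)/t$ tends to a limit $\vartheta$, this implies $\liminf_{t'\to0}\tau(t')\le\vartheta$. Lemma \ref{Slice} then gives $\tau(t)\le\vartheta+Ct$, and so
\begin{equation}\label{GB}
L(t)\le\vartheta t+Ct^2+C\int_0^t\beta .
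\end{equation}

Take first $\rho=r$. Then $\beta\le\delta$ by Lemma \ref{Lifts}, and $\vartheta=\theta(z)\le|I|$ by \eqref{Angle} and the continuity of $\theta$. This proves the first assertion.

Suppose now that $\theta(z_0)=0$ and take $z=z_0$. Let $\Gamma(t)$ be an edge, parametrized by arc length from $z_0$. Its curvature is integrable, so $|\Gamma''|=o(1/t)$ by o-minimality. A point $x\in F$ is at distance $o(r)$ from $\Gamma$. It therefore has a unique nearest point $\Gamma(\rho(x))$, with $\rho\sim r$ and
$$\nabla\rho=\frac{\Gamma'}{1-\langle x-\Gamma,\Gamma''\rangle}=\xi+o(1).$$
So $\beta\to0$. The level curves have diameter $o(t)$, hence length $o(t)$, and $\vartheta=0$.

Choose a definable arc on which $\big||\nabla^P\rho|-1\big|\ge\beta/2$, and parametrize it by $\rho$. It has the form $x(t)=\Gamma(t)+y(t)$ with $y\perp\Gamma'$. Along this arc
$$|x'|^{-1}\le|\nabla^P\rho|\le|\nabla\rho|,\qquad|x'|^2=1-2\langle y,\Gamma''\rangle+|y'|^2,$$
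so $\beta\le C(|y||\Gamma''|+|y'|^2)$. The coordinates of $y$ are monotone, $y'\to0$ and $|y(t)|\le L(t)$. Thus $\int_0^t\beta\le o(1)L(t)$, and \eqref{GB} gives $L(t)\le Ct^2$.

It follows that ${\rm diam}\,{\rm Lk}(z_0,r)\le Cr^2$. Since $z_0$ is generic, the definable function $r^2/(r^2+{\rm diam}\,{\rm Lk}(z,r))$ extends continuously to $(z_0,0)$. So the same bound holds near $(z_0,0)$. We conclude because $\ell\le C\,{\rm diam}\,{\rm Lk}$. \endproof

\section{Lipschitz-Killing curvatures and lower curvature bounds}
We keep the notation of Section 3. If $X$ is a normal pseudomanifold, Lemma \ref{Fermi} makes $X^\circ$ a connected $C^1$ manifold with boundary, with a continuous metric.

\begin{lemma}\label{Sobolev}
Let $X$ be a normal pseudomanifold. The Sobolev space $H^1$ of $(X,d,\mu)$ is the usual space $H^1(X^\circ)$, and the Lipschitz functions with compact support in $X^\circ$ are dense in it. Every $u\in H^1$ with $|\nabla u|\le1$ has a $1$-Lipschitz representative.
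\end{lemma}
\proof By \eqref{Tube}, the logarithmic cut-off functions equal to $0$ on $T_{r^2}(\Sigma)$ and to $1$ outside $T_r(\Sigma)$ have energy $O(1/|\log r|)$ on bounded sets. Truncation, cut-off and local mollification then give the density in $H^1(X^\circ)$. The slope of a Lipschitz function $u$ equals $|\nabla u|$ almost everywhere, so the two spaces coincide. If $|\nabla u|\le1$, then $u$ is $1$-Lipschitz for the inner metric of $X^\circ$, and Lemma \ref{Paths} applies. \endproof

Until the end of Proposition \ref{Bounded}, $X$ is a normal pseudomanifold with $\Ric_X\ge K$. We fix a Lipschitz function $f$ with compact support, and we put
$$\lambda=|K|+2,\qquad u=(\lambda-\Delta)^{-1}f\in H^1.$$
The maximum principle gives $\lambda|u|\le\|f\|_\infty$ and $|\Delta u|\le2\|f\|_\infty$. We also put
$$\sigma=1-\frac1m,\qquad M=1+2\|f\|_\infty+2\|\nabla f\|_\infty,\qquad v=(|\nabla u|^\sigma-M^\sigma)_+.$$

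\begin{lemma}\label{Local}
On $X^\circ$, the functions $|\nabla u|^2$ and $v$ are locally bounded and locally in $H^1$. The inequality \eqref{Bochner} with $N=m$ and the inequality $\Delta v\ge0$ hold against non-negative Lipschitz functions with compact support in $X^\circ$.
\end{lemma}
\proof We work on a coordinate ball with the metrics $g_\epsilon$ of Lemma \ref{Smoothing}. On a doubled sheet we extend $u$ and $f$ evenly, and away from the walls we take $g_\epsilon=g$. Let $u_\epsilon$ solve $\Delta_{g_\epsilon}u_\epsilon=\lambda u_\epsilon-f$ with the boundary values of $u$. Then $u_\epsilon\to u$ in $H^1$ and $\lambda|u_\epsilon|\le\|f\|_\infty$. Moreover $u_\epsilon$ is locally in $W^{3,p}$ for all finite $p$, so the Bochner formula applies to it.

Let $\mathcal H$ be a symmetric $m\times m$ matrix, with eigenvalues $|\lambda_1|\ge\cdots\ge|\lambda_m|$. By the Cauchy-Schwarz inequality, $\lambda_1^2\le m\big(({\rm tr}\,\mathcal H)^2+\sum_{i\ge2}\lambda_i^2\big)$. Hence
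$$|\mathcal H|^2\ge(1+\tfrac1m)\lambda_1^2-({\rm tr}\,\mathcal H)^2.$$
We apply this to the Hessian of $u_\epsilon$. With $w=|\nabla u_\epsilon|$ and all operators taken for $g_\epsilon$, the Bochner formula gives, for small $\epsilon$,
$$w\Delta w-\tfrac1m|\nabla w|^2\ge w^2-|\nabla f|w-(\Delta u_\epsilon)^2\ge0\quad\hbox{on }\{w>M\}.$$
The left-hand side equals $\sigma^{-1}w^{2-\sigma}\Delta(w^\sigma)$. So $v_\epsilon=(w^\sigma-M^\sigma)_+$ is subharmonic. By the De Giorgi-Moser estimate, $w$ is locally bounded, uniformly in $\epsilon$. Then $\Delta w^2\ge-C$ locally, and Caccioppoli's inequality bounds $w^2$ and $v_\epsilon$ locally in $H^1$. Both inequalities now pass to the limit. \endproof

The next lemma concerns the model metrics of Lemma \ref{Polar}. It is here that the bound on the angle is used. We write $B_t$ for the ball of radius $t$ centered at $0$ in $\R^{m-2}\times\R^2$, and $(r,\varphi)$ for the polar coordinates of $\R^2$.

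\begin{lemma}\label{Model}
Let $g_0=|dz|^2+dr^2+a(r)^2d\varphi^2$, with $a$ continuous and $cr\le a(r)\le r$. If $h\in H^1(B_R)$ is $g_0$-harmonic, then for $t\le R$,
$$t^{-m}\int_{B_t}|\nabla h|^2\le C(c,m)\,R^{-m}\int_{B_R}|\nabla h|^2 .$$
\end{lemma}
\proof We may assume that $R=1$, that $\int_{B_1}|\nabla h|^2=1$ and that $t\le1/2$. The metric $g_0$ is uniformly equivalent to the Euclidean one and does not depend on $z$. By difference quotients, the $z$-derivatives of $h$ of every positive order are harmonic and have interior $H^1$ bounds. They are bounded on $B_{3/4}$ by the De Giorgi-Moser estimate.

Let $D_r$ be the disc of radius $r$ in $\R^2$. Fix $|z|\le1/2$, and let $e(r)$ be the energy of $h(z,\cdot)$ on $D_r$ for the metric $dr^2+a^2d\varphi^2$. The Sobolev embedding in $z$ gives $e(1/2)\le C$. If $\bar h$ is the mean value of $h(z,\cdot)$ on $\partial D_r$, then for almost every $r$,
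$$e(r)=\int_{\partial D_r}(h-\bar h)\,\partial_rh+\int_{D_r}(h-\bar h)\,\Delta_zh .$$
The circle $\partial D_r$ has length $2\pi a\le2\pi r$. By Wirtinger's inequality, the first term is at most $\frac r2e'(r)$. By Poincar\'e's inequality, the second is at most $Cr^2e(r)^{1/2}$. So $y=e/r^2$ satisfies $y'\ge-Cy^{1/2}$, and therefore $y\le C$ on $]0,1/2]$. It remains to integrate over $|z|\le t$ and to recall that $\nabla_zh$ is bounded. \endproof

\begin{proposition}\label{Decay}
Each point of $\Sigma\setminus\Sigma'$ has a neighborhood $\mathcal U$ such that
$$\int_{\mathcal U\cap T_r(\Sigma)}|\nabla u|=O(r^2).$$
For each bounded set $B$, we also have $\int_{B\cap T_r(\Sigma')}|\nabla u|=O(r^2)$.
\end{proposition}
\proof Since $u$ and $\Delta u$ are bounded, $\int\eta^2|\nabla u|^2\le C\int(\eta^2+|\nabla\eta|^2)$ for all Lipschitz $\eta$ with compact support. So on tubes of volume $O(r^3)$, the integral of $|\nabla u|^2$ is $O(r)$ and that of $|\nabla u|$ is $O(r^2)$. This applies to $\Sigma'$ by \eqref{Tube}. It also applies near a point $z_0\in\Sigma\setminus\Sigma'$ with $\theta(z_0)=0$, by Proposition \ref{Length} and the coarea formula.

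Suppose that $\theta(z_0)>0$. We use the coordinates of Lemma \ref{Polar}, centered at a point $z_1$ near $z_0$, and Campanato's iteration. If $I=[0,\pi]$, we extend $g$, $u$ and $f$ by reflection. Let $g_0$ be the metric of Lemma \ref{Model} with
$$a(r)=\min\big(r,\ell(z_1,r)/|I|\big).$$
By Lemma \ref{Polar} and Proposition \ref{Length}, $|g-g_0|\le C\delta(t)g_0$ on $B_t$. The axis $\{r=0\}$ has zero capacity, so $u$ is an $H^1$ solution of its equation on a whole ball $B_{t_0}$, with $t_0$ independent of $z_1$.

Put $t_j=2^{-j}t_0$ and $\delta_j=\delta(t_j)$. Let $\|\cdot\|_j$ be the quadratic mean on $B_{t_j}$, and let $e_j=1+\|\nabla u\|_j$. Let $h_j$ be the $g_0$-harmonic function on $B_{t_j}$ with the boundary values of $u$. Testing both equations with $u-h_j$, and using Poincar\'e's inequality and $t_j\le\delta_j$, we get
$$\|\nabla(u-h_j)\|_j\le C\delta_je_j .$$
On $B_{t_{j+1}}$, the function $h_{j+1}-h_j$ is harmonic with the boundary values of $u-h_j$. So also $\|\nabla(h_{j+1}-h_j)\|_{j+1}\le C\delta_je_j$. On $B_{t_J}$ we write
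$$u=h_0+\sum_{j\le J-2}(h_{j+1}-h_j)+(u-h_{J-1}),$$
and Lemma \ref{Model} gives $e_J\le Ce_0+C\sum_{j<J}\delta_je_j$. Since $\sum\delta_j<\infty$, Gronwall's lemma bounds $e_J$, uniformly in $J$ and $z_1$. Thus $\int_{B_t}|\nabla u|\le Ct^m$. Near $z_0$, the tube $T_r(\Sigma)$ is covered by $Cr^{2-m}$ such balls of radius $Cr$. \endproof

\begin{proposition}\label{Bounded}
The function $|\nabla u|^2$ is bounded and belongs to $H^1$.
\end{proposition}
\proof Put $p=1/\sigma>1$ and $\psi=(1+v)^{p/2}$, so that $\psi^2\le\max(1,|\nabla u|)$. Testing $\Delta v\ge0$ with $\eta^2(1+v)^{p-1}$ gives
\begin{equation}\label{Cacc}
\int\eta^2|\nabla\psi|^2\le m\int\eta\,\psi\,|\nabla\psi||\nabla\eta|<\infty
\end{equation}
for all Lipschitz $\eta\ge0$ with compact support in $X^\circ$.

Let $Z$ be $\Sigma$ or $\Sigma'$, and suppose that \eqref{Cacc} is known for supports disjoint from $Z$. Let $\eta\geq0$ be a Lipschitz function with compact support such that the integral of $\psi^2$ over ${\rm supp}\,\eta\cap T_r(Z)$ is $O(r^2)$. We claim that \eqref{Cacc} holds for $\eta$. Take $\chi_r$ with values in $[0,1]$, equal to $0$ on $T_{r/2}(Z)$ and to $1$ outside $T_r(Z)$, with $|\nabla\chi_r|\le2/r$. By \eqref{Cacc} for $\eta\chi_r$,
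$$\int\eta^2\chi_r^2|\nabla\psi|^2\le m^2\int\psi^2|\nabla(\eta\chi_r)|^2\le C.$$
So $\eta\nabla\psi\in L^2$. The term of \eqref{Cacc} that contains $\nabla\chi_r$ is then at most $C\big(\int_{T_r(Z)}\eta^2|\nabla\psi|^2\big)^{1/2}$, which tends to $0$. This proves the claim.

By Proposition \ref{Decay} and \eqref{Tube}, the claim applies first to $Z=\Sigma$ and supports disjoint from $\Sigma'$, and then to $Z=\Sigma'$ and arbitrary compact supports. Now $\nabla\psi=0$ almost everywhere on $\{v=0\}$, and $\psi^2\le|\nabla u|^2$ on $\{v>0\}$. So \eqref{Cacc} gives
$$\int\eta^2|\nabla\psi|^2\le m^2\int|\nabla u|^2|\nabla\eta|^2 .$$
Letting $\eta\to1$ with $\|\nabla\eta\|_\infty\to0$, we find that $\psi$ is constant on $X^\circ$. Thus $q=|\nabla u|^2$ is bounded, and so $q\in L^2$.

By Lemma \ref{Local}, $\Delta q\ge-2|\nabla u||\nabla f|$ on $X^\circ$. Testing with $\eta^2q$ gives $\int\eta^2|\nabla q|^2\le4\int q^2|\nabla\eta|^2+C$ for $0\le\eta\le1$. The cut-off functions of Lemma \ref{Sobolev}, followed by cut-offs at infinity, show that $q\in H^1$. \endproof

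We now drop the standing hypotheses. The following observation goes back to Cheeger and Colding \cite{CC}.

\begin{lemma}\label{Avoid}
Suppose that $(X,d,\mu)$ is $\RCD(K,N)$. Let $Z$ be closed and definable, of dimension at most $m-2$, and let $p\in X\setminus Z$. For almost every $q$, the geodesic from $p$ to $q$ avoids $Z$.
\end{lemma}
\proof Let $B$ be a bounded Borel set of points $q$ for which $\gamma_q$ meets $Z$. There is $t_0>0$ such that, for small $r$, each of these geodesics spends a time at least $cr$ in $T_r(Z)$ during $[t_0,1]$. By (R2) and \eqref{Tube}, $cr\,\mu(B)\le Cr^2$. So $\mu(B)=0$. \endproof

\begin{theorem}\label{MainRic}
Let $X\subset\R^n$ be a closed connected definable set of dimension $m\ge2$ and let $K\in\R$. The following conditions are equivalent:
\begin{enumerate}
\item $X$ is a normal pseudomanifold and $\Ric_X\ge K$,
\item $(X,d,\mu)$ is an $\RCD(K,m)$ space,
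\item $(X,d,\mu)$ is an $\RCD(K,N)$ space for some finite $N$.
\end{enumerate}
\end{theorem}
\proof Assume (1). By (R1) and Lemma \ref{Sobolev}, we only have to prove \eqref{Bochner} with $N=m$. If $u=(\lambda-\Delta)^{-1}f$ with $f$ Lipschitz of compact support, it follows from Lemma \ref{Local}, Proposition \ref{Bounded} and the density statement of Lemma \ref{Sobolev}. In general, if $u,\Delta u\in H^1$, then $\lambda u-\Delta u$ is a limit in $H^1$ of such functions $f_j$. The corresponding $u_j$ and $\Delta u_j$ converge in $H^1$ to $u$ and $\Delta u$, and \eqref{Bochner} passes to the limit. This proves (2), which implies (3).

Assume (3). Since $\mu$ has full support, $X$ has pure dimension $m$. By Lemma \ref{Fermi}, the tangent cone at a point of a wall with $j$ sheets consists of $j$ half-spaces glued along their boundary. Its geodesics branch if $j\ge3$. So $j\le2$ by (R2), and $X^\circ$ is a manifold with boundary.

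Let $\mathcal U\subset X$ be open and connected, and let $Z$ be closed and definable, of dimension at most $m-2$. Let $B$ be a ball whose triple lies in $\mathcal U$. By Lemma \ref{Avoid}, any two points of $B\setminus Z$ are joined to a common point of $B$ by geodesics in $\mathcal U\setminus Z$. So $B\setminus Z$ lies in a single component of $\mathcal U\setminus Z$. As $Z$ is nowhere dense, $\mathcal U\setminus Z$ is connected. Thus $X$ is a normal pseudomanifold.

It remains to check the three curvature conditions. On an $m$-dimensional stratum, \eqref{Bochner} holds pointwise for smooth $u$ with compact support. Choosing $u$ with a given gradient and zero Hessian at a point gives $\Ric\ge K$.

Near a wall, we use the coordinates of Lemma \ref{Fermi} on each sheet. Let $u=u_0(x)u_1(s)$, where $u_0$ and $u_1$ are smooth with small support and $u_1=1$ near $0$. Then $u$ is in the domain of $\Delta$, and $\Delta u$ and $q=|\nabla u|^2$ are Lipschitz. So $-\int\langle\nabla q,\nabla\chi\rangle\ge-C\int\chi$ for $\chi=\chi_0(x)(1-s/\epsilon)_+$, where $\chi_0\ge0$ is a test function. Letting $\epsilon\to0$, we find that the sum over the sheets of $\partial_sq|_{s=0}$ is non-negative. By Lemma \ref{Fermi}, this sum is $2A(\nabla u_0,\nabla u_0)$. Hence $A\ge0$.

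Finally, suppose that $\theta(z_0)>|I|$ at a point of $\Sigma\setminus\Sigma'$. By Lemmas \ref{Polar} and \ref{Paths}, which use no curvature hypothesis, the tangent cone at $z_0$ is the product of $\R^{m-2}$ with the Euclidean cone over a circle of length $>2\pi$ or over an arc of length $>\pi$. Geodesics branch at the vertex of such a cone, which contradicts (R2). We conclude by \eqref{Angle}. \endproof

\begin{theorem}\label{MainSec}
Let $X\subset\R^n$ be a closed connected definable set of dimension $m\ge2$ and let $\kappa\in\R$. Then $(X,d)$ is an Alexandrov space of curvature $\ge\kappa$ if and only if $X$ is a normal pseudomanifold and $\sec_X\ge\kappa$.
\end{theorem}
\proof Suppose that $(X,d)$ has curvature $\ge\kappa$. Then the $m$-dimensional strata have sectional curvature $\ge\kappa$. The other conditions follow from (R3) and Theorem \ref{MainRic}.

Conversely, let $X$ be a normal pseudomanifold with $\sec_X\ge\kappa$. We first check that $X^\circ$ has curvature $\ge\kappa$ locally, which is clear off the walls. Near a wall, the local form of Toponogov's theorem \cite[\S3.5]{BGP} applies to the metrics of Lemma \ref{Smoothing} on a ball independent of $\epsilon$. The four-point comparison passes to their limit $g$. A single sheet embeds isometrically in its double, so it inherits the comparison.

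By Theorem \ref{MainRic}, $X$ is $\RCD((m-1)\kappa,m)$. By Lemma \ref{Avoid}, every point of $X^\circ$ is joined to almost every point by a shortest path lying in $X^\circ$. By Lemma \ref{Paths}, the completion of $X^\circ$ is $(X,d)$. We conclude with (R4). \endproof

The classical comparison theorems can now be read on the Lipschitz-Killing curvatures. We denote by $\Theta_m(X,x)$ the density of $X$ at $x$, which is the top localized polar length of \cite{Du}.

\begin{corollary}\label{CorGlobal}
Let $X$ be a normal pseudomanifold with $\Ric_X\ge K$.
\begin{enumerate}
\item At every point, whatever the codimension of its stratum, $0<\Theta_m(X,x)\le1$.
\item If $K=m-1$, then $X$ is compact, ${\rm diam}(X,d)\le\pi$ and $\mu(X)\le s_m$.
\item If $K=0$ and $(X,d)$ contains a line, then $(X,d)$ is isometric to a product $\R\times Y$.
\end{enumerate}
\end{corollary}
\proof The density can be computed with the balls of $d$, since $d(x,y)/|x-y|\to1$. So these are the Bishop-Gromov and Myers theorems \cite{St}, the Bishop inequality \cite{DG} and the splitting theorem \cite{Gi} for the space of Theorem \ref{MainRic}. \endproof

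In the other direction, metric information gives bounds on the curvature measures. The first statement below extends the main theorem of \cite{B1}. In the second, nothing is assumed on the complexity of the sets or on their embeddings.

\begin{corollary}\label{CorLimit}
If $(X,d,\mu)$ is $\RCD(K,N)$, then $4\pi\Lambda_{m-2}(X,-)\ge mK\mu$. If $(X,d)$ is a pointed Gromov-Hausdorff limit of definable normal pseudomanifolds $X_j$ with $\sec_{X_j}\ge\kappa$, then $X$ is a normal pseudomanifold and $\sec_X\ge\kappa$.
\end{corollary}
\proof For the first statement, apply Theorem \ref{MainRic} and sum over coordinate subspaces. For the second, apply Theorem \ref{MainSec} twice, since the four-point comparison passes to limits. \endproof

Let us comment on the hypotheses. The topological condition cannot be dropped. Three half-spaces with a common boundary satisfy $\sec_X\ge0$, and so do two tangent spheres of dimension at least three, but their geodesics branch.

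There is no analogous theorem for upper bounds. The cone $\{x_1^2+x_2^2=x_3^2+x_4^2\}\subset\R^4$ is a normal pseudomanifold with non-positive sectional curvature away from the origin, which has codimension three. Its link has a closed geodesic of length $\sqrt2\,\pi<2\pi$, so no neighborhood of the origin is ${\rm CAT}(\kappa)$, for any $\kappa$.

We do not know whether the positivity of the measure $\Lambda_{m-2}(X,-)$ alone restricts the topology of $X$, as positive scalar curvature does for manifolds.

\end{document}
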